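\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\bP}{{\mathbb P}}
\newcommand{\ff}{{\mathbf f}}
\newcommand{\bg}{{\mathbf g}}
\newcommand{\be}{{\mathbf e}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\Lb}{\overline{L}}
\newcommand{\hhat}{{\widehat h}}
\newcommand{\sd}{{\mathsf d}}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ram}{Ram}
\DeclareMathOperator{\Rat}{Rat}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\supp}{supp}

\begin{document}

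\title[Split rational maps of unbounded degree]{Uniform Dynamical Manin-Mumford and a sharp Dynamical Bogomolov theorem for split rational maps of unbounded degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $f$ and $g$ be compositions of arbitrarily many rational functions of bounded degree and height, with no long block of factors of exceptional type. Let $C\subset\bP^1\times\bP^1$ be a transversal curve of bounded degree, and let $\delta$ be the supremum of the degrees of the maps $(f^n,g^m)$ restricted to $C$. We prove that $C$ contains $O(\delta)$ preperiodic points, and that the essential minimum of the canonical height on $C$, truncated at $1$, has order exactly $1/\delta$. The constants depend neither on the degrees of $f$ and $g$ nor on a field of definition. In particular, the Arakelov-Zhang pairing of $f$ and $g$ is comparable to the reciprocal of the largest degree of a common right factor of their iterates. The height estimates also hold for non-periodic sequences of such factors over $\Qbar$.
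\end{abstract}

\maketitle

\section{Introduction}

We prove a form of the Dynamical Manin-Mumford and Dynamical Bogomolov Conjectures for split endomorphisms $(f,g)$ of $\bP^1\times\bP^1$ in which the constants are independent of $\deg f$ and $\deg g$. What matters is the size of the composition factors of the two maps, and not their number. We also find the order of magnitude of the best constant in the Bogomolov statement: it is the reciprocal of a purely geometric invariant of the curve.

We begin with some terminology. A curve $C\subset\bP^1\times\bP^1$ is \emph{transversal} if it is irreducible and both coordinates $x,y$ are non-constant on it. Its \emph{bidegree} $(a,b)$ consists of the degrees of $x$ and $y$ on $C$; the bidegree is at most $D$ if $a,b\le D$. For rational functions $f,g$ of degrees at least $2$, put
$$\delta(C)=\sup_{n,m\ge0}\ \deg\bigl(C\longrightarrow (f^n,g^m)(C)\bigr)\in\{1,2,\dots,\infty\}.$$
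Over $\Qbar$, we let $\ess(C)$ be the infimum of the numbers $t$ such that infinitely many points of $C(\Qbar)$ satisfy $\hhat_f(x)+\hhat_g(y)\le t$.

A \emph{parabolic orbifold} is a $\Q$-divisor $\Delta=\sum_p(1-1/\nu_p)[p]$ of degree $2$ on $\bP^1$, where $\nu_p\in\{1,2,\dots,\infty\}$. A block $(f_1,\dots,f_R)$ of rational functions is \emph{flat} if there are parabolic orbifolds $\Delta_0,\dots,\Delta_R$ such that each $f_i$ is an orbifold covering from $\Delta_{i-1}$ to $\Delta_i$, that is,
\begin{equation}\label{covering}
f_i^*\Delta_i-\Ram(f_i)=\Delta_{i-1}.
\end{equation}
This is the analogue for blocks of an \emph{exceptional} map (a Latt\`es map, or a conjugate of a monomial or of a Chebyshev polynomial up to sign).

The height of a rational function over $\Qbar$ is the Weil height of its coefficient vector. A finite family of complex rational functions has \emph{height at most $H$} if the smallest $\Qbar$-subvariety of $\prod_i\Rat_{d_i}$ containing it has a Zariski dense set of $\Qbar$-points all of whose entries have height at most $H$. Over $\Qbar$ this has the obvious meaning. Every finite family has finite height, by Noether normalization and specialization to roots of unity.

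\begin{theorem}\label{main}
Given $d\ge2$, $H\ge0$, $R\ge6$ and $D\ge1$, there are $\epsilon>0$ and $M$ with the following property. Let
$$f=f_p\circ\cdots\circ f_1,\qquad g=g_q\circ\cdots\circ g_1,$$
where $p,q\ge1$ are arbitrary and the factors are complex rational functions with degrees in $[2,d]$, forming a family of height at most $H$. Assume that no $R$ consecutive terms of the periodic sequence $f_1,\dots,f_p,f_1,\dots$ form a flat block. Let $C$ be a transversal curve of bidegree at most $D$, and let $\delta=\delta(C)$.
\begin{enumerate}
\item[(i)] $C$ contains at most $M\delta$ preperiodic points of $(f,g)$. If $C$ and the factors are defined over $\Qbar$ and $\delta<\infty$, then
$$\#\bigl\{(x,y)\in C(\Qbar):\ \hhat_f(x)+\hhat_g(y)\le\epsilon/\delta\bigr\}\le M\delta.$$
\item[(ii)] If $C$ and the factors are defined over $\Qbar$, and the factors of $g$ also satisfy the condition on flat blocks, then (with $1/\infty=0$)
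$$\frac{\epsilon}{\delta}\le\min\{1,\ess(C)\}\le\frac{M}{\delta}.$$
\item[(iii)] $C$ contains infinitely many preperiodic points if and only if it is preperiodic under $(f^{\ell_1},g^{\ell_2})$ for some $\ell_1,\ell_2\ge1$ with $\deg f^{\ell_1}=\deg g^{\ell_2}$. Over $\Qbar$, this is also equivalent to $\ess(C)=0$.
\end{enumerate}
\end{theorem}

Every pair $(f,g)$ with $f$ not exceptional satisfies the standing hypotheses with $p=q=1$ and $R=6$ (Lemma~\ref{flat lemma}). Thus part~(iii) is the main theorem of Ghioca, Nguyen and Ye \cite{GNY}, which comes out of our proof of the new parts (i) and~(ii).

The two conjectures are due to Zhang \cite{ZhangLec}. The theorem of \cite{GNY} was extended to $(\bP^1)^n$ in \cite{GNY2,MSW}. DeMarco, Krieger and Ye \cite{DKY} then asked for bounds that are uniform among maps of a given degree. After partial results, including \cite{DKY,MS,GY}, such bounds were obtained by Ji and Yap \cite{JY} and by DeMarco and Mavraki \cite{DM}; the relative conjectures for non-exceptional split families were proved by Ji and Xie \cite{JX}. In all these uniform theorems the degrees of the maps are bounded. Theorem~\ref{main} is uniform in the degrees, and part~(ii) is a two-sided estimate, of which we know no earlier instance.

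When $C$ is the diagonal, L\"uroth's theorem identifies $\delta(C)$ with the supremum $\delta(f,g)$ of the degrees of the common right composition factors of an iterate of $f$ and an iterate of $g$. We obtain an estimate for the Arakelov-Zhang pairing $\langle f,g\rangle$ of \cite{PST}.

\begin{corollary}\label{pairing}
Let $f,g$ be as in Theorem~\ref{main}(ii). Then $f$ and $g$ have $O(\delta(f,g))$ common preperiodic points, and
$$\langle f,g\rangle\asymp\frac1{\delta(f,g)},$$
with constants depending only on $d$, $H$ and $R$.
\end{corollary}

\begin{remark}
The linear dependence on $\delta$ in (i) is optimal, and the dependence of the constants on $d$ and on $R$ cannot be removed; see Section~\ref{examples}. We have not been able to decide whether the dependence on $H$ is necessary in~(i). The bounds of \cite{JY,DM} do not depend on heights, so they and Theorem~\ref{main} are complementary.
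\end{remark}

The periodicity of the sequence of factors plays no role in the height estimates. Let $\cR=\cR(d,H)$ be the infinite set of all rational functions over $\Qbar$ with degree in $[2,d]$ and height at most $H$. A \emph{word} is a sequence $\ff=(f_n)_{n\ge1}$ of rational functions with degrees in $[2,d]$. It is \emph{nowhere flat} if no $R$ consecutive letters form a flat block. For words $\ff,\bg$ we always write
$$F_n=f_n\circ\cdots\circ f_1,\quad D_n=\deg F_n,\qquad G_m=g_m\circ\cdots\circ g_1,\quad E_m=\deg G_m .$$
A word in $\cR$ has the canonical height $\hhat_\ff=\lim h\circ F_n/D_n$ introduced by Kawaguchi \cite{Kaw}. We define $\delta(C)$ and $\ess(C)$ as before, using $(F_n,G_m)$ and $\hhat_\ff,\hhat_\bg$.

\begin{theorem}\label{words}
Given $d,H,R,D$, there are $\epsilon>0$ and $M$ with the following property. Let $\ff,\bg$ be words in $\cR$, with $\ff$ nowhere flat. Let $C$ be a transversal curve over $\Qbar$ of bidegree at most $D$, and let $\delta=\delta(C)$.
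\begin{enumerate}
\item[(i)] If $\delta<\infty$, then at most $M\delta$ points of $C(\Qbar)$ satisfy $\hhat_\ff(x)+\hhat_\bg(y)\le\epsilon/\delta$.
\item[(ii)] If $\bg$ is also nowhere flat, then $\epsilon/\delta\le\min\{1,\ess(C)\}\le M/\delta$. In particular, $\ess(C)=0$ if and only if $\delta=\infty$.
\end{enumerate}
\end{theorem}

Here is the strategy. As in \cite{GNY}, small points force the two canonical measures on a curve to agree, now only approximately, and this produces local symmetries in the sense of Levin \cite{Levin}. The repelling periodic points used in \cite{GNY,Levin} are not available uniformly in the degree. We use instead the forward images of $C$, which have bounded genus. If such an image has large degree and small height, then over a suitable disc it consists mostly of graphs, and these graphs are equidistributed. Comparing two nearby graphs and rescaling by the Brody-Zalcman method gives an entire curve with a translation symmetry, and hence a flat block. This bounds the degrees of the images and proves~(i). For~(ii), we apply the same bound to fibre products of $C$ with itself, and add a deformation argument.

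The extraction of graphs from curves of small genus comes from the theory of laminar currents \cite{Duj,dT}. It was combined with arithmetic equidistribution by Ji and Xie \cite{JX2}, for a different problem. Our equidistribution estimate is the regularization argument of Favre and Rivera-Letelier \cite{FRL}, with the constants followed as in \cite{DKY}. Lemma~\ref{interpolation} is an elementary relative of the quantitative fundamental inequality of Mavraki and Yap \cite{MY}.

Sections~\ref{dynamics} and~\ref{heights} contain the dynamical and arithmetic preliminaries. In Section~\ref{symmetries} we show that small symmetries force flatness, and in Section~\ref{gap section} we bound the degree of a curve of small height and small genus. Section~\ref{converse} treats the converse direction. The proofs are completed in Section~\ref{conclusion}, and Section~\ref{examples} gives examples. Implied constants may always depend on $d$, $H$ and $R$.

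\section{Dynamics of a word of rational functions}\label{dynamics}

\subsection{Flat blocks}
The signatures of the parabolic orbifolds are
$$(2,2,2,2),\quad(3,3,3),\quad(2,4,4),\quad(2,3,6),\quad(2,2,\infty),\quad(\infty,\infty).$$
These orbifolds are the genus zero quotients of $\C$ by infinite discrete groups of orientation preserving isometries. Relation~\eqref{covering} says that the order $\nu$ at $f_i(p)$ is the order at $p$ times the local degree. A map of degree at least $2$ is exceptional exactly when it is a self-covering of a parabolic orbifold; see \cite{DH,Milnor}.

\begin{lemma}\label{flat lemma}
\textup{(a)} For fixed degrees $d_i\ge2$, the flat blocks of length $R$ form a Zariski closed subset of $\prod_i\Rat_{d_i}$, defined over $\Q$.

\textup{(b)} If the block $(f,\dots,f)$ of length $6$ is flat, then $f$ is exceptional.
\end{lemma}

\begin{proof}
(a) Consider the divisors with one of the first four signatures, allowing the points to coincide. They are parametrized by a projective variety. Such a divisor either is a parabolic orbifold or has a coefficient at least $7/6$, and all parabolic orbifolds occur. Suppose that $\Delta_0,\dots,\Delta_R$ are such divisors satisfying \eqref{covering}. A coefficient at least $7/6$ in $\Delta_R$ would give $\deg\Delta_0\ge2^R/6>2$. So the coefficients of $\Delta_R$, and then those of every $\Delta_i$, are at most $1$. The flat locus is therefore the image of a closed set under a proper projection.

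(b) Let $F$ be a covering of parabolic orbifolds of degree at least $32$. A point of finite order $\nu\le6$ has at least six preimages, of which at most four are singular; so $\nu$ is the largest local degree over that point. A point of infinite order has at most two preimages, so some local degree over it exceeds $6$. Hence $F$ determines both orbifolds. Applying this to $F=f^5$ gives $\Delta_0=\Delta_1$.
\end{proof}

\subsection{Local estimates}
The extensions to $\Qbar$ of each place of $\Q$ carry a Galois invariant probability measure. We write $\int dv$ for the sum of the corresponding integrals and $\int_\infty dv$ for the archimedean one. We identify archimedean places with complex embeddings, and $1_\infty$ is their indicator function. Norms are Euclidean at these places and sup norms elsewhere, and $\dist\le1$ is the chordal distance.

Let $\tilde f$ be a homogeneous lift of a map $f$ of degree $k\in[2,d]$. Put
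\begin{align*}
\varphi_{f,v}(z)&=\frac1k\log\frac{\|\tilde f(\tilde z)\|_v}{\|\tilde f\|_v\|\tilde z\|_v^{k}},&
\kappa_v(f)&=2\log\frac{\|\tilde f\|_v^{2k}}{|\Res\tilde f|_v}+c_d1_\infty(v).
\end{align*}
For a suitable constant $c_d$, the usual resultant estimates give the following facts. We have $|\varphi_{f,v}|\le\kappa_v(f)$, and $f$ is $e^{\kappa_v(f)}$-Lipschitz. The function $\varphi_{f,v}$ is $e^{\kappa_v(f)}$-Lipschitz if $v$ is archimedean, and is constant on discs of radius $e^{-\kappa_v(f)}$ otherwise. By the product formula,
\begin{equation}\label{kappa}
\int\kappa_v(f)\,dv\ll1\qquad(f\in\cR).
\end{equation}

Let $\theta$ be the shift on words. For words in $\cR$, telescoping gives a constant $c_0$ with
\begin{equation}\label{height basics}
|\hhat_\ff-h|\le c_0,\qquad \hhat_{\theta^n\ff}\circ F_n=D_n\hhat_\ff .
\end{equation}
So the heights of two words with the same first $n$ letters differ by at most $2c_0/D_n$. Also, preimages under $F_n$ of roots of unity give infinitely many points of arbitrarily small height. We put
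$$u_{\ff,v}=\sum_{n\ge1}\frac{\varphi_{f_n,v}\circ F_{n-1}}{D_{n-1}}.$$
If $\ff$ has period $p$, then $\hhat_\ff$ is the canonical height of $F_p$, and $u_{\ff,v}$ is a potential for its canonical measure $\mu_{\ff,v}$.

\subsection{Tame words and their measures}
Over $\C$ we drop the index $v$. Let $\omega$ be the spherical area form of mass $1$, and let $\mu_\ff=\omega+dd^cu_\ff$. Fix a constant $C_0$, to be chosen in Section~\ref{gap section}, and call a complex word \emph{tame} if $\kappa(f_n)\le C_0n^2$ for all $n$. Tame words form a compact metrizable space for the product topology, and $u_\ff$ depends continuously on $\ff$ in the uniform norm. For a tame word, $\mu_\ff$ is a probability measure, $u_{\theta^n\ff}=O(n^2)$ for $n\ge1$, and
\begin{equation}\label{pullback}
D_n\mu_\ff=F_n^*\mu_{\theta^n\ff}=F_n^*\omega+dd^c(u_{\theta^n\ff}\circ F_n).
\end{equation}
The map $F_n$ is $e^{O(n^3)}$-Lipschitz. So the oscillation of $u_\ff$ on a disc of radius $r$ is at most $re^{O(n^3)}+O(n^22^{-n})$, for every $n$. Choosing $n$ suitably and integrating against a cut-off function, we find $c>0$ such that
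\begin{equation}\label{nonconcentration}
\mu_\ff\bigl(B(z,e^{-N})\bigr)\ll\exp(-cN^{1/3})
\end{equation}
for all tame $\ff$, all $z$ and all $N\ge1$. In particular $\mu_\ff$ has no atoms. We will use freely that $\sigma_k^*\mu_{\ff_k}\to\sigma^*\mu_\ff$ weakly if tame words $\ff_k$ tend to $\ff$ and holomorphic maps $\sigma_k$ tend locally uniformly to $\sigma$.

\section{Heights and the equidistribution of small points}\label{heights}

\subsection{Uniform equidistribution}
For a finite set $Y\subset\bP^1(\Qbar)$, let $[Y]_v$ be the uniform probability measure on $Y$ at the place $v$. Let $\sd$ be the Kantorovich distance between probability measures on $\bP^1(\C)$, which metrizes weak convergence.

\begin{lemma}\label{equidistribution}
Let $\bg$ be a periodic word in $\cR$, and suppose that $\hhat_\bg\le\eta$ on $Y$. Then for all $n\ge1$,
$$\int_\infty\sd([Y]_v,\mu_{\bg,v})^2\,dv\ll\eta+2^{-n}+\frac n{|Y|}.$$
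\end{lemma}

\begin{proof}
The normalized Arakelov-Green function of $\mu_{\bg,v}$ is
$$\mathcal G_v(z,w)=-\log\dist_v(z,w)+u_{\bg,v}(z)+u_{\bg,v}(w)+c_v.$$
Here $c_v\le2\sup|u_{\bg,v}|$, because $\mathcal G_v$ has mean zero. We use three standard facts \cite{BR,FRL}. First, $\int\mathcal G_v(z,w)\,dv=\hhat_\bg(z)+\hhat_\bg(w)$ for $z\ne w$. Second, $I_v(\rho)=\iint\mathcal G_v\,d\rho\,d\rho\ge0$ for every probability measure $\rho$ with continuous potential on the Berkovich line. Third, at archimedean places $\sd(\rho,\mu_{\bg,v})^2\ll I_v(\rho)$, by the Cauchy-Schwarz inequality for the Dirichlet form.

Let $r_v=2^{-n1_\infty(v)}\exp(-\sum_{k\le n}\kappa_v(g_k))$. Replace each point of $Y$ by the uniform measure on the chordal circle of radius $r_v$ about it, or by the Berkovich point of that radius. Call the resulting probability measure $\rho_v$. On a disc of radius $r_v$, the oscillation of $u_{\bg,v}$ is
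$$\ll2^{-n}1_\infty(v)+\sum_{k>n}2^{-k}\kappa_v(g_k),$$
and the integral of this bound is $O(2^{-n})$ by \eqref{kappa}. Regularization increases $-\log\dist_v(z,w)$ by at most $O(r_v^21_\infty(v))$. So the off-diagonal terms contribute at most $2\eta+O(2^{-n})$ to $\int I_v(\rho_v)\,dv$. Each diagonal term is at most $\log(1/r_v)+4\sup|u_{\bg,v}|+O(1_\infty(v))$, which has integral $O(n)$. Finally, $\sd([Y]_v,\rho_v)\ll2^{-n}$.
\end{proof}

\subsection{Curves of small height}
Let $\ff,\bg$ be periodic words in $\cR$. Let $Z$ be a transversal curve over $\Qbar$ of bidegree $(a,b)$, with normalization $\tilde Z$, and put $\lambda=b/a$. Let $\Lb_1,\Lb_2$ be the pull-backs to $\tilde Z$, by $x$ and by $y$, of the canonical adelic metrized line bundles of the two words. Then $\Lb_1^2=\Lb_2^2=0$. Write $\langle Z\rangle=\Lb_1\cdot\Lb_2\ge0$, with intersection numbers normalized like absolute heights.

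We need two results on integrable adelic metrized $\Q$-line bundles on a curve. The fundamental inequality states that if $\deg L>0$, then
$$\liminf h_{\Lb}(t_k)\ge\frac{\Lb^2}{2\deg L}$$
for every sequence of distinct points $t_k$. On a curve it needs no positivity of the metrics \cite{Aut}, \cite[\S4]{CL}. The Hodge index theorem of Faltings and Hriljac states that $\Lb^2\le0$ if $\deg L=0$; see \cite{YZ} for the adelic form.

\begin{lemma}\label{curve lemma}
\textup{(a)} We have $\langle Z\rangle\le(a+b)\ess(Z)$.

\textup{(b)} For distinct points $t_k\in Z$ with $\hhat_\ff(x(t_k))=0$, we have
$$\limsup\hhat_\bg(y(t_k))\le2\langle Z\rangle/a.$$

\textup{(c)} For archimedean $v$, let $dd^cw_v=y^*\mu_{\bg,v}-\lambda x^*\mu_{\ff,v}$ on $\tilde Z_v(\C)$. Then $\int_\infty\|\nabla w_v\|_{L^2}^2\,dv\ll\lambda\langle Z\rangle$.
\end{lemma}

\begin{proof}
For (a) and (b), apply the fundamental inequality to $\Lb_1+\Lb_2$ and to $2\lambda\Lb_1-\Lb_2$. For (c), twist the degree zero bundle $\Lb_2-\lambda\Lb_1$ by the functions $w_v$ so that its archimedean curvature vanishes. Its self-intersection $-2\lambda\langle Z\rangle$ then increases by a fixed positive multiple of $\int_\infty\|\nabla w_v\|^2_{L^2}\,dv$. The result is nonpositive by the Hodge index theorem.
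\end{proof}

\subsection{From many small points to a small essential minimum}

\begin{lemma}\label{interpolation}
Let $\ff,\bg$ be words in $\cR$, and let $Z$ be a transversal curve over $\Qbar$ of bidegree $(a,b)$, with irreducible equation $P=0$.

\textup{(a)} We have $\ess(Z)\ll(h(P)+a+b)/a$.

\textup{(b)} Given $D'$ and $\epsilon_0>0$, there are $M'$ and $\epsilon'>0$, independent of the words, with the following property. If $a,b\le D'$ and more than $M'$ points of $Z$ satisfy $\hhat_\ff(x)+\hhat_\bg(y)\le\epsilon'$, then $\ess(Z)\le\epsilon_0$.
\end{lemma}

\begin{proof}
(a) For almost all roots of unity $\zeta$, the polynomial $P(\zeta,y)$ has $a$ roots, and the sum of their heights is at most $h(P)+O(a+b)$. Now use \eqref{height basics}.

(b) We first claim that if $Z$ has more than $4ab$ affine points with $h(x),h(y)\le B$, then $h(P)\ll(B+1)(a+b)$.

Let $V$ be the space of polynomials of degree at most $2b$ in $x$ and $2a$ in $y$. Let $I\subset V$ consist of the multiples of $P$, so that $\dim I=(a+1)(b+1)\ge\frac14\dim V$. By B\'ezout's theorem, the annihilator of $I$ is spanned by evaluations at the given points, each of height $\ll(B+1)(a+b)$. A subspace and its annihilator have the same height, so Hadamard's inequality gives $h(I)\ll(B+1)(a+b)\dim I$. On the other hand, the lemmas of Gauss and Gelfond show that multiplication by $P$ multiplies norms by at least $e^{-O(a+b)1_\infty(v)}\|P\|_v$. Hence $h(I)\ge(h(P)-O(a+b))\dim I$, and the claim follows. (See \cite[Chapters 1 and 2]{BG} for these facts.)

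Now let $T>1$, choose $n,m$ with $T\le D_n,E_m<dT$, and put $\epsilon'=1/(dT)$. The images of the given points on $Z'=(F_n,G_m)(Z)$ have coordinates of height at most $c_0+1$. If $M'$ is large in terms of $D'$ and $T$, there are enough of them to apply the claim to $Z'$. The two entries of the bidegree of $Z'$ have ratio at most $dD'$. So by (a), the essential minimum of $Z'$ for the shifted words is bounded independently of $T$. Therefore $\ess(Z)\ll_{D'}1/T$, and we take $T$ large.
\end{proof}

\section{From symmetries to flat blocks}\label{symmetries}

In this section all words are complex. The last step of the next proof goes back to Ritt's study of periodic functions with a multiplication theorem \cite{Ritt}.

\begin{proposition}\label{entire}
Let $\be$ be a tame word, and let $\Psi:\C\to\bP^1$ be a non-constant holomorphic map with bounded spherical derivative. If $\nu=\Psi^*\mu_\be$ is invariant under real translations, then every initial block of $\be$ is flat.
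\end{proposition}

\begin{proof}
Let $F_n$ denote the partial compositions of $\be$, and write $\zeta=s+it$. The support of $\nu$ is a nonempty union of horizontal lines, and $\nu$ has infinite mass. Since $\nu=\Psi^*\omega+dd^c(u_\be\circ\Psi)$, the masses of unit discs are uniformly bounded.

\emph{Step 1. Every biholomorphic germ $\tau$ at a point $\zeta_0\in\supp\nu$ with $\tau^*\nu=\nu$ is affine.}

Suppose first that $\tau'$ is real on $\supp\nu$ near $\zeta_0$. If the line through $\zeta_0$ is not isolated in $\supp\nu$, then $\operatorname{Im}\tau'$ vanishes identically, so $\tau'$ is constant. If the line is isolated, then near $\zeta_0$ and near $\tau(\zeta_0)$ the measure $\nu$ is a multiple of length on a line. So $|\tau'|$ is constant on that line, and again $\tau'$ is constant.

Suppose now that $\tau'$ is not real at some point of $\supp\nu$. Near that point, $\nu$ is invariant under the flows of the pointwise independent vector fields $\partial_s$ and $\tau^*\partial_s$. Hence $\partial_s\nu=0$ and $\partial_t\nu$ is a smooth multiple of $\nu$, so $\nu$ has a smooth positive density there. Both flows are conformal. They are therefore isometries of the conformal metric with area form $\nu$, and this metric has constant curvature $K$. Thus, on some open set $U\subset\bP^1$, the measure $\mu_\be$ is the area of a conformal metric of curvature $K$. We show that $K=0$.

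Take a small geodesic ball $B(z_0,10r)\subset U$. Cover $\overline B(z_0,3r)$ by finitely many balls $B_i$ of radius $r/4$ centred in it. By \eqref{pullback}, no subsequence of $(F_n)$ is normal on any ball in $U$. By Montel's theorem, for large $n$ the sets $F_n(B_i)$ and $F_n(B(z_0,r))$ have spherical area greater than $1/2$, so they meet. We obtain germs $\gamma_i$, from a point of $B_i$ to a point of $B(z_0,r)$, with $F_n\circ\gamma_i=F_n$. They preserve $\mu_\be$ by \eqref{pullback}, so they extend to isometric embeddings $B_i\to B(z_0,2r)$.

It follows that $F_n(\overline B(z_0,3r))=F_n(B(z_0,2r))$. This set is open and closed, so it is $\bP^1$. Hence $\mu_{\theta^n\be}/D_n$ is the area of a closed orbifold of curvature $K$, covered by a ball of radius $2r$. Closed hyperbolic $2$-orbifolds have area bounded below, and quotients of the round sphere by finite rotation groups have diameter bounded below. Since $r$ is arbitrarily small, $K=0$.

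For such an $n$, the measure $\nu=(F_n\circ\Psi)^*\mu_{\theta^n\be}/D_n$ has a density whose logarithm is harmonic outside a discrete set. This density depends only on $t$, so it is $e^{\alpha t+\beta}$. The bound on unit discs gives $\alpha=0$. Thus $|\tau'|=1$, and $\tau$ is affine.

\emph{Step 2.} Let $\Psi_n=F_n\circ\Psi$ for $n\ge0$, and let $\Lambda_n$ be the group of affine maps $\tau$ with $\Psi_n\circ\tau=\Psi_n$. As $\Psi_n$ is non-constant, $\Lambda_n$ is a discrete group of isometries. So $\C/\Lambda_n$ is a compact Riemann surface with at most two punctures.

By Step~1, $\Lambda_n$ acts transitively on the fibre of $\Psi_n$ over any point of $\supp\mu_{\theta^n\be}$ which is not a critical value. There are uncountably many such points. By Picard's theorem, the induced map $\C/\Lambda_n\to\bP^1$ extends across the punctures and has degree one. The group $\Lambda_n$ is infinite because $\nu$ has infinite mass, so it defines a parabolic orbifold $\Delta_n$. The $n$-th letter of $\be$ is the natural map $\C/\Lambda_{n-1}\to\C/\Lambda_n$, which is a covering from $\Delta_{n-1}$ to $\Delta_n$.
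\end{proof}

The next proposition takes the place of Levin's theorem. It detects flatness at a prescribed position $j$ of a word, from one symmetry of a suitable size.

\begin{proposition}\label{small symmetries}
For $j$ in an infinite set of positive integers, let $\ff^j$ be a tame word such that $\theta^j\ff^j$ is tame and tends to $\be$. Put $\mu_j=\mu_{\ff^j}$. Let $U'\Subset U$ be discs in $\C$ with $\liminf\mu_j(U')>0$. Suppose that $\tau_j(z)=z+\varepsilon_j(z)$ is univalent on $U$, that $\tau_j^*\mu_j=\mu_j$, and that
$$\sup_U|\varepsilon_j|=O(e^{-j^4}),\qquad \bigl\|\log|\varepsilon_j|\bigr\|_{L^1(U)}=O(j^{25}).$$
Then every initial block of $\be$ is flat.
\end{proposition}

\begin{proof}
The $L^1$ bound shows that $\varepsilon_j$ has $O(j^{25})$ zeros in a fixed neighbourhood of $\overline{U'}$. Let $r=e^{-\sqrt j}$. By \eqref{nonconcentration}, the discs of radius $5r$ about these zeros have total $\mu_j$-mass $o(1)$. Covering $U'$ by $O(r^{-2})$ discs of radius $r$, we find a point $p$ such that $\mu_j(B(p,r))\gg r^2$ and $\varepsilon_j$ has no zero in $B(p,4r)$. On the latter disc, $-\log|\varepsilon_j|$ is positive and harmonic, with mean $O(j^{25}r^{-2})$. Harnack's inequality gives
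\begin{equation}\label{harnack}
|\varepsilon_j'/\varepsilon_j|\ll j^{25}r^{-3}\quad\text{on }B(p,3r).
\end{equation}

Let $F$ be the composition of the first $j$ letters of $\ff^j$, and let $F^\#$ be its spherical derivative. By \eqref{pullback} and the tameness of $\theta^j\ff^j$, the $F^*\omega$-mass of $B(p,2r)$ is $\gg2^jr^2$. So $F^\#\gg2^{j/2}$ somewhere in this disc. Let $z_j$ maximize $(3r-|z-p|)F^\#(z)$ on $B(p,3r)$; the maximum $m_j$ is $\gg r2^{j/2}$. Choose $\rho_j\in\C$ with $|\rho_j|=1/F^\#(z_j)$ such that $t_j=\varepsilon_j(z_j)/\rho_j$ is positive. Then
$$e^{-O(j^3)}\le|\rho_j|\ll2^{-j/2},$$
and in particular $t_j\to0$.

The maps $\Psi_j(\zeta)=F(z_j+\rho_j\zeta)$ satisfy $\Psi_j^\#(0)=1$ and $\Psi_j^\#(\zeta)\le(1-|\zeta|/m_j)^{-1}$ for $|\zeta|<m_j$. So a subsequence converges to a non-constant $\Psi:\C\to\bP^1$ with bounded spherical derivative. Along it, $\nu_j=\Psi_j^*\mu_{\theta^j\ff^j}$ tends to $\nu=\Psi^*\mu_\be$.

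In the coordinate $\zeta$, the map $\tau_j$ preserves $\nu_j$. By \eqref{harnack}, it has the form $\zeta\mapsto\zeta+t_j(1+o(1))$, uniformly on compact sets. For a smooth test function $\psi$ we get
$$0=t_j^{-1}\int(\psi\circ\tau_j-\psi)\,d\nu_j\longrightarrow\int\partial_s\psi\,d\nu .$$
Thus $\nu$ is invariant under real translations, and Proposition~\ref{entire} applies.
\end{proof}

\section{From small height to bounded degree}\label{gap section}

The following theorem is the core of the paper. We allow several components because this is needed in Section~\ref{converse}. Genus always means geometric genus.

\begin{theorem}\label{gap}
Given $d,H,R$ and $A\ge1$, there are $\epsilon_0>0$ and $M_0$ with the following property. Let $\ff,\bg$ be words in $\cR$, with $\ff$ nowhere flat, and let $\lambda\in[1/A,A]$. Let $Z_1,\dots,Z_s$ be distinct transversal curves over $\Qbar$, such that $Z_i$ has bidegree $(a_i,\lambda a_i)$, genus at most $Aa_i$, and $\ess(Z_i)\le\epsilon_0$. Then $a_1+\dots+a_s\le M_0$.
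\end{theorem}

\begin{proof}
Otherwise there is a sequence of such data, indexed by $k$, in which $a=\sum a_i\to\infty$ and $\max_i\ess(Z_i)\to0$. We suppress the index $k$ and write $Z=\bigcup Z_i$. Replace $\ff,\bg$ by the periodic words which repeat their first $k$ letters. By \eqref{height basics}, the essential minima still tend to $0$. The first $k$ letters of $\ff$ contain no flat block of length $R$.

By Lemma~\ref{curve lemma}(a),(b), there is a set $X$ of $k$ points with $\hhat_\ff=0$ such that, for each $x\in X$, the fibre $Y_x=\{y:(x,y)\in Z\}$ consists of $a$ distinct points on which $\hhat_\bg$ is uniformly $o(1)$. Let $w_v$ be given by Lemma~\ref{curve lemma}(c) on each component. That lemma and Lemma~\ref{equidistribution} show that
$$\eta_v=\frac{\|\nabla w_v\|_{L^2}^2}{a}+\sd([X]_v,\mu_{\ff,v})+\frac1{|X|}\sum_{x\in X}\sd([Y_x]_v,\mu_{\bg,v})$$
satisfies $\int_\infty\eta_v\,dv\to0$.

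\emph{Step 1: the choice of a complex embedding.} Fix $j\ge1$ and let $k\ge j+R$. By \eqref{kappa} and Markov's inequality, we can choose $C_0=C_0(d,H)$ so that $\ff$, $\theta^j\ff$ and $\bg$ are all tame at a set of archimedean places of measure at least $9/10$.

By Lemma~\ref{flat lemma}, for each choice of degrees the flat locus is cut out of the affine variety $\prod\Rat_{d_i}$ by finitely many regular functions over $\Q$. One of them takes a nonzero value of bounded height at $(f_{j+1},\dots,f_{j+R})$. This value is bounded away from $0$ at a set of archimedean places of measure at least $9/10$.

Hence there is a compact set $\mathcal K$ of non-flat complex blocks, independent of $j$ and $k$, and there are embeddings $v=v(j,k)$, with the following properties. The three words are tame at $v$, the block $(f_{j+1},\dots,f_{j+R})$ lies in $\mathcal K$, and $\eta_v\to0$ as $k\to\infty$. From now on we work over $\C$ through these embeddings.

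For each $j$, pass to a subsequence in $k$ along which $(\ff,\bg,\lambda)$ converges, say to $(\ff^j,\bg^j,\lambda_j)$. Let $\mu_j,\nu_j$ be the measures of $\ff^j,\bg^j$. Next pass to a subsequence in $j$ along which these triples converge and $\theta^j\ff^j\to\be$. Denote the limits of $\mu_j,\nu_j,\lambda_j$ by $\mu_\infty,\nu_\infty,\lambda_\infty$. The first $R$ letters of $\be$ form a block in $\mathcal K$, which is not flat. We will contradict Proposition~\ref{small symmetries}.

\emph{Step 2: many symmetries.} Choose at least $10(2+3A)$ disjoint discs in $\C$ centred at points of $\supp\mu_\infty$. On the normalization of $Z$, the map $x$ has total ramification at most $(2+2A)a$, and $y^*\omega$ has mass at most $Aa$. So over one of the discs, say $U$, the sum of these two quantities is at most $a/10$. After passing to subsequences, $U$ is independent of $k$ and $j$.

A component of $x^{-1}(U)$ of degree $m\ge2$ has ramification at least $m-1\ge m/2$. Hence at least $4a/5$ components are graphs of maps in
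$$\mathcal N=\Bigl\{\sigma:U\to\bP^1\text{ holomorphic}:\ \int_U\sigma^*\omega\le\tfrac12\Bigr\}.$$
This family is compact by Montel's theorem. For large $k$, at least $a/2$ of these graphs carry Dirichlet energy of $w_v$ at most $\eta_v^{1/2}$; call them \emph{good}. As $k\to\infty$, every limit of good graphs belongs to the compact set
$$\Sigma_j=\{\sigma\in\mathcal N:\ \sigma^*\nu_j=\lambda_j\mu_j\text{ on }U\}.$$

Let $B$ be a closed disc concentric with $U$, so small that $2B\subset U$ and every $\sigma\in\mathcal N$ maps $2B$ to a set of diameter at most $1/10$. For large $j$, the interior of $B$ has positive $\mu_j$-mass. Since $\eta_v\to0$, we can choose $x_k\in X\cap B$ with $[Y_{x_k}]\to\nu_j$. We may assume that $x_k\to x\in B$. The values at $x_k$ of the good graphs make up at least half of $Y_{x_k}$. Therefore
\begin{equation}\label{half}
\nu_j\bigl(\{\sigma(x):\sigma\in\Sigma_j\}\bigr)\ge\tfrac12 .
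\end{equation}

\emph{Step 3: two symmetries at the right distance.} Give $\mathcal N$ the uniform distance $\dist_B$ on $B$. In one of finitely many charts, truncate the Taylor series of each $\sigma$ after $O(j^4)$ terms, and round the coefficients to precision $e^{-O(j^4)}$. This covers $\Sigma_j$ by $e^{O(j^8)}$ subsets of diameter at most $e^{-j^4}$. If all of them had diameter at most $e^{-j^{25}}$, then by \eqref{nonconcentration} the left side of \eqref{half} would be at most $\exp(O(j^8)-cj^{25/3})$. This is impossible for large $j$. So there are $\sigma_j,\tilde\sigma_j\in\Sigma_j$ with
$$e^{-j^{25}}\le\dist_B(\sigma_j,\tilde\sigma_j)\le e^{-j^4}.$$

Along a subsequence, both converge to the same map $\sigma$. It is non-constant because $\sigma^*\nu_\infty=\lambda_\infty\mu_\infty$. In a chart containing $\sigma(2B)$, the subharmonic functions $j^{-25}\log|\sigma_j-\tilde\sigma_j|$ are bounded above on $2B$, and their maxima on $B$ are bounded below. They are therefore bounded in $L^1(B)$.

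As $\mu_\infty$ has no atoms, some point of $\supp\mu_\infty$ in the interior of $B$ is not critical for $\sigma$. On a fixed small disc about this point, $\tau_j=\sigma_j^{-1}\circ\tilde\sigma_j$ is univalent and preserves $\mu_j$, and $|\tau_j(z)-z|\asymp|\sigma_j(z)-\tilde\sigma_j(z)|$. Proposition~\ref{small symmetries} now shows that the first $R$ letters of $\be$ form a flat block, a contradiction.
\end{proof}

\section{From large $\delta$ to small height}\label{converse}

For the rest of the paper, $C$ is a transversal curve of bidegree $(a,b)$ with $a,b\le D$, and implied constants may depend on $D$. Let $e_{n,m}$ be the degree of $C\to C_{n,m}=(F_n,G_m)(C)$. Let $m(n)$ be the least $m$ with $E_m\ge D_n$, and put $C_n=C_{n,m(n)}$. This curve has genus at most $D^2$, and its bidegree $(a_n,b_n)$ satisfies
\begin{equation}\label{bidegree}
a_n=\frac{aD_n}{e_{n,m(n)}},\qquad \frac1D\le\frac{b_n}{a_n}\le dD,\qquad a_{n+1}\le da_n .
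\end{equation}
Heights on $C_n$ are taken with respect to $\theta^n\ff$ and $\theta^{m(n)}\bg$. So the map $C\to C_n$ multiplies heights by a factor between $D_n$ and $dD_n$. We fix $\epsilon_0$ and $M_0$ as in Theorem~\ref{gap}, with $A=dD^2$.

\subsection{The images have bounded degree}

\begin{proposition}\label{early}
Let $\ff,\bg$ be nowhere flat words in $\cR$, and let $C$ be defined over $\Qbar$. Then $a_n\ll1$ whenever $D_n\le\delta(C)$.
\end{proposition}

\begin{proof}
We first prove the following claim.

\emph{Let $W$ be a morphism of degree $e$ from the normalization $\tilde C$ onto a smooth curve, through which some $F_{n'}\circ x$ factors. If $D_k\ge3D^2e$, then $F_k\circ x$ takes at most $M_0$ values on each fibre of $W$.}

Let $\Gamma$ be the normalization of a component of $\{(t,t'):W(t)=W(t')\}$. Its two projections to $\tilde C$ have the same degree $\gamma$. The total ramification of $W$ is at most $2e+2D^2$. The ramification index of the first projection at a point over $(t,t')$ is at most that of $W$ at $t'$. By the Riemann-Hurwitz formula,
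$$\operatorname{genus}(\Gamma)-1\le\gamma(e+2D^2)\le\gamma D_k.$$
Let $Z_\Gamma$ be the image of $\Gamma$ under $(F_k(x(t)),F_k(x(t')))$, and let $e'$ be the degree of $\Gamma\to Z_\Gamma$. Then $Z_\Gamma$ has bidegree $(a',a')$ with $a'=\gamma aD_k/e'$, and its genus is at most $1+\gamma D_k/e'\le2a'$. Since $\hhat_\ff(x(t))=\hhat_\ff(x(t'))$ on $\Gamma$, the essential minimum of $Z_\Gamma$ for $(\theta^k\ff,\theta^k\ff)$ is zero. By Theorem~\ref{gap}, the union of the curves $Z_\Gamma$ has degree at most $M_0$ over the first factor. This proves the claim. The same statement holds for $\bg$ and $y$.

Now choose $n',m'$ with $e=e_{n',m'}\ge D_n$, and let $W$ be the map from $\tilde C$ to the normalization of $C_{n',m'}$. Let $l$ be least with $E_l\ge3D^2e$, and put $m=m(n)\le l$. By the claim for $\bg$, the function $G_m\circ y$ takes at most $M_0E_l/E_m$ values on a fibre of $W$. So the map $W'$ from $\tilde C$ to the normalization of its image under $(W,G_m\circ y)$ satisfies
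$$E_m\ll\frac{eE_m}{M_0E_l}\le\deg W'\le DE_m .$$
Apply the claim to $W'$, with $k$ least such that $D_k\ge3D^3E_m$. We get $e_{k,m}\ge\deg W'/M_0\gg D_n$. Since $k\ge n$ and $D_k\ll D_n$, we have $e_{n,m}\ge e_{k,m}D_n/D_k\gg D_n$. Now use \eqref{bidegree}.
\end{proof}

\subsection{Curves whose images have bounded degree are rigid}

\begin{proposition}\label{rigid}
Given $d,R,M_1$, there is an integer $L$ with the following property. Let $\ff,\bg$ be complex words, with $\ff$ nowhere flat, and let $0=m_0\le m_1\le\dots\le m_L$. Then there are only finitely many transversal curves $Z$ such that $Z_i=(F_i,G_{m_i})(Z)$ has bidegree at most $M_1$ for all $0\le i\le L$. If the words are in $\cR$, the heights of the equations of these curves are bounded in terms of $d,H,R,M_1$.
\end{proposition}

\begin{proof}
These curves form a constructible set. If it is infinite, it has a member $Z=\{P=0\}$ which is defined over an algebraic closure $k$ of $\C(s)$ but not over $\C$. Normalize one coefficient of $P$ to be $1$. Then the derivative $P_s$ of $P$ with respect to $s$ does not vanish identically on $Z$.

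In the two-dimensional space $\Omega_{k(Z)/\C}$ we have $P_xdx+P_ydy+P_sds=0$. So $dx,dy$ form a basis, and the component of $ds$ along $dx$ is $-P_xdx/P_s$. Let $\alpha$ be the image of this component in $\Omega_{k(Z)/k}$. It is a nonzero $1$-form on $\tilde Z$, and its number of zeros and poles, with multiplicity, is bounded in terms of $M_1$.

Write $x_i,y_i$ for the coordinates on $Z_i$. Since $dx_i$ and $dy_i$ are multiples of $dx$ and $dy$, the decomposition of $ds$ is already defined over $k(Z_i)$. Thus $\alpha$ is the pull-back of a form $\alpha_i$ on $\tilde Z_i$. The map $Z\to Z_i$ has degree at least $D_i/M_1$, and a zero or a multiple pole of $\alpha_i$ would give at least that many zeros or poles of $\alpha$. Hence there is $i_0=i_0(M_1)$ such that $\alpha_i$ has no zeros and at most simple poles for $i\ge i_0$.

Put $I=i_0+R$, take $L>I$, and write $\alpha=\phi\,dx_I$. Let $\Gamma$ be a component of $\{(t,t')\in\tilde Z^2:x_I(t)=x_I(t')\}$. The function $\phi(t)/\phi(t')$ on $\Gamma$ has degree bounded in terms of $d,R,M_1$. It is the ratio of the two pull-backs of $\alpha_L$, so it factors through the image of $\Gamma$ in $\tilde Z_L^2$. The function $x_L$ has degree at least $D_L$ on $\Gamma$, and at most $M_1^2$ on this image. So $\phi(t)/\phi(t')$ is constant or has degree at least $D_L/M_1^2$. We choose $L$ so large that it must be constant.

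All conjugates of $\phi$ over $k(x_I)$ are now constant multiples of $\phi$. Taking the norm, we see that some power $\alpha^N$ is the pull-back of an $N$-differential $\beta_I$ on the $x_I$-line. For $i_0\le i\le I$, let $\beta_i$ be its pull-back to the $x_i$-line, and put $\Delta_i=-\operatorname{div}(\beta_i)/N$. These divisors have degree $2$ and satisfy \eqref{covering}. Suppose that $t\in\tilde Z_i$ lies over $p$ with ramification index $\nu$, and let $c$ be the coefficient of $p$ in $\Delta_i$. Then
$$\nu(1-c)=1+\operatorname{ord}_t\alpha_i\in\{0,1\}.$$
So each $\Delta_i$ is a parabolic orbifold, and $(f_{i_0+1},\dots,f_I)$ is flat. This contradiction proves finiteness.

If a curve $Z$ as in the statement exists, then $E_{m_L}\le M_1^2D_L$, so there are boundedly many possibilities for the $m_i$ and for the degrees of the letters involved. For each possibility, consider the tuples $(f_1,\dots,f_L,g_1,\dots,g_{m_L},P)$ which satisfy the bidegree conditions and have $(f_{i_0+1},\dots,f_I)$ not flat. They form a constructible set over $\Q$, and forgetting $P$ has finite fibres. By Noetherian induction, this set has a finite stratification such that, on each stratum, the normalized coefficients of $P$ satisfy monic equations whose coefficients are rational functions of the letters, regular on the stratum. This bounds $h(P)$.
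\end{proof}

\section{Conclusion of the proof of Theorems~\ref{main} and~\ref{words}}\label{conclusion}

\begin{proposition}\label{count}
There are $\epsilon_1>0$ and $M_2$, depending only on $d,H,R,D$, with the following property. Let $\ff,\bg$ be words in $\cR$, with $\ff$ nowhere flat, and let $C$ be defined over $\Qbar$. If more than $M_2D_n$ points of $C$ satisfy $\hhat_\ff(x)+\hhat_\bg(y)\le\epsilon_1/D_n$, then $a_k\le M_0$ for all $k\le n$.
\end{proposition}

\begin{proof}
Take $M',\epsilon'$ from Lemma~\ref{interpolation}(b), for $\epsilon_0$ and $D'=d^2DM_0$. Put $M_2=DM'$ and $\epsilon_1=\epsilon'/d$. We argue by induction on $k$. The curve $C_k$ has bidegree at most $D'$: this is clear for $k=0$, and follows from \eqref{bidegree} and the inductive hypothesis otherwise. The fibres of $C\to C_k$ have at most $DD_k$ points. So $C_k$ has more than $M'$ points of height at most $\epsilon'$, and hence $\ess(C_k)\le\epsilon_0$. Theorem~\ref{gap} gives $a_k\le M_0$.
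\end{proof}

\begin{proof}[Proof of Theorem~\ref{words}]
(i) Let $n$ be least with $D_n>M_0\delta$. Then $a_n>M_0$ by \eqref{bidegree}, so the hypothesis of Proposition~\ref{count} fails for this $n$. As $D_n\le dM_0\delta$, part (i) holds with any $M\ge dM_0M_2$ and $\epsilon\le\epsilon_1/(dM_0)$.

(ii) The lower bound follows from (i), taking $\epsilon\le1$. By Proposition~\ref{early}, there is $M_1$ such that $C_n$ has bidegree at most $M_1$ whenever $D_n\le\delta$. Let $L$ be given by Proposition~\ref{rigid}. If $\delta<d^L$, the upper bound holds with $M\ge d^L$.

Otherwise, consider any $n$ with $D_{n+L}\le\delta$. Proposition~\ref{rigid}, applied to the shifted words with $m_i=m(n+i)-m(n)$, bounds the height of the equation of $C_n$. By Lemma~\ref{interpolation}(a), $\ess(C_n)\ll1$, and so $\ess(C)\ll1/D_n$. If $\delta$ is finite, the largest such $n$ has $D_n>\delta/d^{L+1}$. If $\delta=\infty$, we let $n\to\infty$.
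\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\ff,\bg$ be the periodic words formed by the factors. Since $e_{n,m}$ is nondecreasing in $n$ and $m$, the two definitions of $\delta(C)$ agree. So (ii) and the second assertion of (i) follow from Theorem~\ref{words}.

Next we show that, over $\C$, if $C$ has more than $M_2D_n$ preperiodic points, then $a_n\le M_0$. Spread out the factors, the curves $C$ and $C_n$, and a finite set of more than $M_2D_n$ preperiodic points, over an irreducible $\Qbar$-variety. On a dense open subset of it, the following are preserved: the degrees of the factors; the irreducibility and the bidegrees of $C$ and of its image $C_n$; the distinctness and preperiodicity of the points; and, by Lemma~\ref{flat lemma}, the non-flatness of the finitely many blocks of length $R$ in $\ff$. By Chevalley's theorem and the definition of height at most $H$, this open set has a $\Qbar$-point at which all the factors lie in $\cR$. Proposition~\ref{count}, applied at that point, gives $a_n\le M_0$. Choosing $n$ least with $D_n>M_0\delta$ now proves the first assertion of~(i).

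For (iii), suppose that $C$ has infinitely many preperiodic points, or that we are over $\Qbar$ and $\ess(C)=0$. By what we just proved, or by Proposition~\ref{count}, $a_n\le M_0$ for all $n$. The words have finitely many shifts, and the integers $m(n+i)-m(n)$ with $i\le L$ are bounded. So by Proposition~\ref{rigid} the curves $C_n$ lie in a finite set. Choose $n<n'$ with $C_n=C_{n'}$, $n'-n=p\ell_1$ and $m(n')-m(n)=q\ell_2$ for some integers $\ell_1,\ell_2$. Comparing bidegrees gives $\deg f^{\ell_1}=\deg g^{\ell_2}$, so $\ell_2\ge1$. Applying further letters gives $C_{k,l}=C_{k+p\ell_1,\,l+q\ell_2}$ for all $k\ge n$ and $l\ge m(n)$. Hence $C$ is preperiodic under $(f^{\ell_1},g^{\ell_2})$. The converse is the elementary \cite[Lemma~6.1]{GNY}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{pairing}]
For the diagonal $C$ we have $\langle f,g\rangle=\langle C\rangle$, and $\ess(C)\le2c_0$ by \eqref{height basics}. Lemma~\ref{curve lemma}(a),(b) gives $\frac12\ess(C)\le\langle C\rangle\le2\ess(C)$. Now apply Theorem~\ref{main}.
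\end{proof}

\section{Examples}\label{examples}

In the following examples $C$ is the diagonal.

\subsection{The count is sharp}
Let $f=z^2+z$ and $g=(z^2-z)\circ f^k$. The hypotheses of Theorem~\ref{main}(i) hold with $d=2$, $H=0$ and $R=6$, for every $k$. The finite critical orbit of $f$ stays in $(-1,0)$, so $f^{-k}(0)$ has $2^k$ points. All of them are preperiodic for both maps.

On the other hand, $\delta(f,g)=2^k$. Indeed, by Engstrom's theorem (see \cite[Section~7]{GNY}), a larger common right factor of iterates would force $f^{k+1}$ and $g$ to differ by an affine map on the left. The same would then hold for $z^2+z$ and $z^2-z$, whose critical points differ.

\subsection{The parameters $d$ and $R$ are needed}
Let $f=z^{2^k}+1$ and $g=z^{3^k}+1$. The degrees are coprime, so $\delta(f,g)=1$, while the roots of unity show that $\ess(C)\ll2^{-k}$. With the trivial factorizations we may take $H=0$ and $R=6$, and only $d$ grows with $k$. With factorizations into maps of degrees $2$ and $3$ we may take $d=3$ and $H=0$, and only $R$ grows.

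\subsection{The parameter $H$}
Let $\phi,\psi$ be non-exceptional maps of coprime degrees, and let $\alpha,\beta\in\bP^1(\C)$. Choose M\"obius maps $\eta,\eta'$ with $\phi^n(\eta(\alpha))=\alpha$ and $\psi^n(\eta'(\beta))=\beta$. Every point of $\phi^{-n}(\alpha)\cap\psi^{-n}(\beta)$ is then preperiodic for both $\eta\circ\phi^n$ and $\eta'\circ\psi^n$. So a version of Theorem~\ref{main}(i) independent of $H$ would bound this intersection uniformly in $n,\alpha,\beta$. That is a uniform statement about small orbits in the sense of \cite{Schmidt}, and our method does not reach it.

\end{document}
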